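\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem,fullpage,hyperref}
\setlist[enumerate,1]{label=(\roman*)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Leb}{Leb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\newtheorem{exa}[prop]{Example}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\title{A sharp feedback threshold for deterministic homogenisation of fast-slow systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

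\begin{document}
\maketitle

\begin{abstract}
We study fast-slow systems with feedback,
\[ x_{k+1}=x_k+\eps^2a(x_k,y_k)+\eps b(x_k,y_k),\qquad y_{k+1}=Ty_k+\eps^\beta c(x_k,y_k), \]
where $\beta\ge1$, for almost every nonrenormalisable quadratic map $T$. Under explicit nondegeneracy conditions, we prove that homogenisation holds if and only if $\beta>2$, and we identify subsequential limits for $\beta\le2$. As a consequence, homogenisation fails for fully coupled systems whose frozen fast maps are all smoothly conjugate to $T$, despite uniform exponential mixing and linear response. Along subsequences, the slow variable instead follows an ordinary differential equation on the time scale $\eps^{-3/2}$.
\end{abstract}

\section{Introduction}
Let $T:M\to M$ be a chaotic map with invariant probability measure $\mu$, and let a slow variable in $\R^d$ evolve by
\begin{equation}\label{eq:slow}
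x_{k+1}=x_k+\eps^2a(x_k,y_k)+\eps b(x_k,y_k),\qquad x_0=\xi,
\end{equation}
where $b(x,\cdot)$ has $\mu$-mean zero for every $x$. \emph{Homogenisation} means that $X_\eps(t)=x_{[t/\eps^2]}$ converges weakly to a diffusion as $\eps\to0$. When $y_{k+1}=Ty_k$, this is known for large classes of nonuniformly hyperbolic maps \cite{KM,KKM2,CFKMZ}. Fleming-V\'azquez \cite{F2} showed that a functional correlation bound is sufficient, and that $T$ may vary in a family for which this bound is uniform.

In these results the slow variable has no influence on the fast one. Physical models usually have such feedback, and the natural goal is the \emph{fully coupled} problem $y_{k+1}=T_{x_k}y_k$; see the discussion in \cite{KKM1}. Averaging theorems and diffusion limits with feedback are known for uniformly hyperbolic fast dynamics \cite{D,Ki,DL} and for dispersing billiards \cite{CD}. Engel, Gkogkas \& Kuehn \cite{EGK} approach more general fast dynamics by adding noise. The formal limiting equation involves only the correlations of the frozen maps $T_x$ and their linear response. One therefore expects homogenisation when the $T_x$ mix uniformly fast and their invariant measures depend smoothly on $x$.

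We show that this expectation is false for the basic example of smooth nonuniform hyperbolicity, the quadratic family, and we determine how much feedback homogenisation tolerates.

Let $T(y)=v-y^2$ with $v\in(1,2)$, and fix a compact interval $M$, symmetric about $0$, that is mapped into its interior. Write $v_j=T^j0$ and $D_j=(T^j)'(v)$.

\begin{defn}
We call $T$ \emph{admissible} if it is nonrenormalisable and there are $C>0$, $\lambda>1$ such that
\[ |D_j|\ge C^{-1}\lambda^j,\quad |v_j|\ge C^{-1}j^{-C}\quad(j\ge1),\qquad
\lim_{r\to0}\limsup_{n\to\infty}\frac1n\sum_{1\le j\le n,\ |v_j|<r}\log\frac1{|v_j|}=0. \]
\end{defn}

Nonrenormalisable parameters have positive Lebesgue measure \cite{Ja}, and almost all of them are admissible by Avila \& Moreira \cite{AM1}, \cite[Theorems A and B]{AM2}. So are those for which $0$ is nonrecurrent. An admissible map has a unique absolutely continuous invariant probability measure $\mu=\rho\,dy$, which mixes exponentially.

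From now on $T$ is admissible. We couple \eqref{eq:slow} to
\begin{equation}\label{eq:fast}
y_{k+1}=Ty_k+\delta\,c_\eps(x_k,y_k),\qquad \delta=\eps^\beta,\quad\beta\ge1.
\end{equation}
We assume that $c_\eps$ is bounded in $C^2$, that $|c_\eps-c|_\infty=O(\eps)$, and that $a,b,c$ have finite $C^3$ norms. The initial point $y_0$ has a fixed absolutely continuous law on $M$.

Without feedback, the limiting diffusion has generator $\cA=\bar a\cdot\nabla+\frac12\sum_{i,j}\Sigma_{ij}\partial_i\partial_j$, where, with $b=b(x,\cdot)$,
\begin{align*}
\bar a(x)&=\int a(x,\cdot)\,d\mu+\sum_{i\ge1}\int(\partial_xb\circ T^i)\,b\,d\mu,\\
\Sigma(x)&=\int b\otimes b\,d\mu+\sum_{i\ge1}\int(b\otimes b\circ T^i+b\circ T^i\otimes b)\,d\mu.
\end{align*}
The feedback enters through Tsujii's transversality sum \cite{Ts}. Set
\[ J(x)=\sum_{j\ge0}\frac{c(x,v_j)}{D_j},\qquad \sigma_J^2(x)=\nabla J(x)\cdot\Sigma(x)\nabla J(x). \]
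Our first main result places the threshold for homogenisation at $\beta=2$. Weak convergence refers to the Skorohod space $D([0,1],\R^d)$.

\begin{theorem}\label{thm:threshold}
\begin{enumerate}
\item If $\beta>2$, then $X_\eps$ converges weakly to the diffusion with generator $\cA$ started at $\xi$.
\item Let $\beta=2$. Suppose that $J(\xi)\ne0$, that $\nabla J$ has no zeros and that $\Sigma$ is uniformly positive definite. Then there are two sequences $\eps\to0$ along which $X_\eps$ converges to different diffusions.
\item Let $1\le\beta<2$. Suppose that $J(\xi)\neq0$ and $\sigma_J^2(\xi)>0$. Then there is a sequence $\eps\to0$ along which $X_\eps$ has no weakly convergent subsequence.
\end{enumerate}
\end{theorem}

\subsection{The limiting equations}
The density $\rho$ has a Lebesgue point at $0$, with value $\rho_0>0$ (Proposition~\ref{prop:koebe}). For small $t$ and bounded $\phi$, define
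\begin{equation}\label{eq:R}
\cR_t(\phi)=\rho_0\sum_{j\ge0}\int_{-1}^1\big(\phi(T^j(Ts+t))-\phi(T^{j+1}s)\big)\,ds.
\end{equation}

\begin{defn}
A sequence $\delta_i\to0$ is a \emph{scaling sequence} if the limit
\[ \Phi_u(\phi)=\lim_{i\to\infty}\delta_i^{-1/2}\cR_{\delta_iu}(\phi) \]
exists uniformly for $(u,\phi)$ in compact subsets of $\R\times C^1(M)$. We then set
\[ B(x)=\Phi_{J(x)}\big(b(x,\cdot)\big). \]
\end{defn}

By the uniform boundedness principle, the functionals $\Phi_u$ are bounded locally uniformly in $u$. Hence $B$ is a bounded continuous vector field. Our main limit theorem is the following.

\begin{theorem}\label{thm:main}
Let $\eps\to0$ in such a way that $\delta=\eps^\beta$ runs through a scaling sequence.
\begin{enumerate}
\item Let $\beta=2$. If $\nabla J$ has no zeros and $\Sigma$ is uniformly positive definite, then $X_\eps$ converges weakly to the diffusion with generator $\cA+B\cdot\nabla$ started at $\xi$.
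\item Let $1\le\beta<2$, and suppose that $\xi\in\Omega=\{\sigma_J^2>0,\ \nabla J\cdot B\ne0\}$. Then $\dot X=B(X)$, $X(0)=\xi$ has a unique maximal solution $X:[0,t_*)\to\Omega$, and for all $t_0<t_*$,
\[ \sup_{t\le t_0}\big|x_{[t\eps^{-1-\beta/2}]}-X(t)\big|\to0\quad\text{in probability.} \]
\end{enumerate}
\end{theorem}

The next result shows that the hypothesis can always be met and that the new drift is nontrivial. For mean zero $\phi$, let $\sigma^2(\phi)=\int\phi^2d\mu+2\sum_{i\ge1}\int\phi\,\phi\circ T^id\mu$.

\begin{theorem}\label{thm:scaling}
There is a scaling sequence such that, for every mean zero $\phi\in C^1(M)$ with $\sigma^2(\phi)>0$, the function $u\mapsto\Phi_u(\phi)$ is not $C^\infty$ on any open interval. If $0$ is nonrecurrent, then every sequence $\delta_i\to0$ has such a subsequence.
\end{theorem}

\begin{remark}
A sequence asymptotic to a scaling sequence is again one, so we may always take $\eps=n^{-1/2}$ with $n$ an integer, as in \cite{F2}. Theorem~\ref{thm:main}(ii) makes no claim beyond time $t_*$.
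\end{remark}

A fully coupled system whose frozen maps are smoothly conjugate to $T$ takes the form \eqref{eq:fast} with $\beta=1$ after a change of variables. Here is the simplest instance.

\begin{exa}\label{exa}
Let $\phi$ be smooth with $\int\phi\,d\mu=0$, and consider
\[ x_{k+1}=x_k+\eps\phi(y_k-\sin x_k),\qquad y_{k+1}=\sin x_k+T(y_k-\sin x_k). \]
The frozen maps and their invariant measures are translates of $T$ and $\mu$, and the slow increment has mean zero for each of them. Nevertheless, for an open and dense set of $\phi$ and all $\xi\notin\frac\pi2\mathbb Z$, homogenisation fails. Along a sequence $\eps\to0$, the path $x_{[t\eps^{-3/2}]}$ converges for small $t$ to a nonconstant deterministic limit. See Section~\ref{sec:examples}.
\end{exa}

The mechanism is as follows. The fast orbit comes within $\delta^{1/2}$ of the critical point with frequency about $\delta^{1/2}$. The feedback changes the excursion that follows by an amount of order one, which produces a drift of order $\eps\delta^{1/2}$ per step. For autonomous quadratic maps, square root response was established by Baladi, Benedicks \& Schnellmann \cite{BBS}, and half-order calculus was brought to the problem by Baladi \& Smania \cite{BS}. The estimates in \cite{BBS} require the perturbed parameter to be Collet--Eckmann. We cannot exclude parameters, since the slow variable carries the fast map through its periodic windows. The main difficulty is to show that the orbit is not captured there.

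We use the binding argument of Benedicks \& Carleson \cite{BC} and Dolgopyat's combination of standard pairs with the martingale problem \cite{D,DL}. The main new steps are an expansion to order $\delta^{1/2}$ on every standard pair (Lemma~\ref{lem:equi}) and the estimate of the capture probability (Lemmas~\ref{lem:deep} and~\ref{lem:survive}).

Section~\ref{sec:proof} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:threshold}(i). In Section~\ref{sec:scaling} we prove Theorem~\ref{thm:scaling} and the rest of Theorem~\ref{thm:threshold}. Section~\ref{sec:examples} treats fully coupled systems and parameter modulation.

\medskip\noindent\textbf{Notation:} We write $\mu(\phi)=\int\phi\,d\mu$ and $\|\phi\|=|\phi|_\infty+\mathrm{Lip}(\phi)$. Densities are extended by zero, $\Var$ is total variation on $\R$, and $|\cdot|_1$ is the Lebesgue $L^1$ norm. The transfer operator of $T$ with respect to Lebesgue measure is $\cL$. Constants $C$ do not depend on $\eps$, which is always small. Set
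\[ L=\log(1/\eps),\quad K=e^{\sqrt L},\quad\Delta=K^{-2},\quad m=[L^3],\quad h=\eps^{99/100}. \]
We write $A\lesssim A'$ if $A\le K^CA'$. Note that $L^C=K^{o(1)}$ and $K^C=\eps^{-o(1)}$.

\section{Proof of the main result}\label{sec:proof}
Subsection~\ref{sub:prelim} collects estimates for $T$ and its pseudo-orbits. In Subsection~\ref{sub:pairs} we decompose the coupled dynamics into standard pairs, discarding some orbits. We compute expectations on a pair in Subsection~\ref{sub:equi} and estimate the discarded set in Subsection~\ref{sub:deep}. The last two subsections contain the martingale argument.

By approximation in total variation, we may assume that the density of $y_0$ has bounded variation. We may also assume that $\beta\le3$: otherwise absorb $\eps^{\beta-3}$ into $c$ and $c_\eps$, since only bounds on their norms are used when $\beta>2$. Thus $\eps^3\le\delta\le\eps$.

\subsection{Preliminaries}\label{sub:prelim}
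Let $M_0\supset M$ be the largest bounded $T$-invariant interval. We use three known facts about nonrenormalisable Collet--Eckmann maps. First, there is $\theta\in(0,1)$ such that
\begin{equation}\label{eq:mix}
\Big|\int\phi\circ T^j\,w\,dy-\mu(\phi)\int w\,dy\Big|\le C\theta^j|\phi|_\infty\Var w
\end{equation}
for bounded $\phi$ and for $w$ supported in $M_0$, and Lipschitz observables satisfy the central limit theorem \cite{KN}. Second, $\rho$ is bounded away from zero on $[v_2,v_1]$ \cite{Ke,KN}. Third, intervals of monotonicity of $T^j|_{M_0}$ have length at most $C\theta^j$ \cite{NS}.

Note that $\Var(w\,\phi_1\circ T^j)\le C2^j\|\phi_1\|\Var w$. Applying \eqref{eq:mix} twice, with $j$ a small multiple of $i$, shows that $\mu(\phi_1\,\phi_2\circ T^i)$ decays exponentially for Lipschitz $\phi_1,\phi_2$ with $\mu(\phi_2)=0$. In particular, $\bar a$ is Lipschitz and $\Sigma$ has finite $C^2$ norm.

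Let $R_j=\frac12\min_{1\le i\le j}|v_i|\ge C^{-1}j^{-C}$ and $R_0=1$.

\begin{prop}\label{prop:koebe}
\begin{enumerate}
\item If $|T^jz|\le R_j$, then $|(T^j)'(z)|\ge C^{-1}R_j$.
\item $\Leb\{z:|T^jz|\le r\}\le Cr/R_j$ for all $r>0$.
\item There is $\rho_0>0$ such that $\int_{-r}^r|\rho-\rho_0|\,dy\le Cr^{3/2}$ for small $r$.
\end{enumerate}
\end{prop}
\begin{proof}
The inverse branches of $T^j$ are univalent on the complex disc of radius $2R_j$ about $0$. Since $|\cL^j1_{M_0}|_1\le4$, Koebe's theorem gives $\cL^j1_{M_0}\le C/R_j$ and $|(\cL^j1_{M_0})'|\le C/R_j^2$ on $[-R_j,R_j]$. This proves (i) and (ii). Taking $j=[C\log(1/r)]$ in \eqref{eq:mix}, we obtain constants $\rho_r$ with $\int_{-r}^r|\rho-\rho_r|\le Cr^{3/2}$. Then $|\rho_r-\rho_{r'}|\le Cr^{1/2}$ for $r/2\le r'\le r$, and (iii) follows.
\end{proof}

\begin{prop}\label{prop:shift}
Let $w$ be supported in $[-1,1]$, let $|\phi|_\infty\le1$ and let $t$ be small. Put $F_j(s)=\phi(T^j(Ts+t))-\phi(T^{j+1}s)$. Then
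\[ \Big|\int_{|s|>R}F_jw\,ds\Big|\le C\frac{|t|}R\Var w,\qquad \Big|\int F_jw\,ds\Big|\le C\min\{\theta^{j/2},|t|^{1/2}\}\Var w. \]
In particular, \eqref{eq:R} converges and $|\cR_t(\phi)|\le C|t|^{1/2}\log(1/|t|)$.
\end{prop}
\begin{proof}
The function $\cL(w1_{|s|>R})$ has variation at most $CR^{-1}\Var w$. Translating it by $t$ gives the first bound. By \eqref{eq:mix}, the same bound holds with $\theta^j$ in place of $|t|$. The region $|s|\le R$ contributes at most $CR\Var w$. Now optimise in $R$.
\end{proof}

\begin{lemma}\label{lem:bind}
Let $A_p=\sum_{j=1}^p|D_{j-1}/v_j|$ and $C_0=2\sum_{j\ge0}|D_j|^{-1}$. Suppose that $y_1,\dots,y_p\in\mathbb C$ satisfy $|y_1-v|\le\eta$ and $|y_{j+1}-Ty_j|\le\eta$, where $C_0\eta A_p\le1$. Then $|y_j-v_j|\le C_0\eta|D_{j-1}|$ for $j\le p$, and hence $\sum_{j\le p}|y_j/v_j-1|\le C_0\eta A_p$.
\end{lemma}
\begin{proof}
With $e_j=y_j-v_j$ we have $|e_{j+1}/D_j|\le(1+\frac12|e_j/v_j|)|e_j/D_{j-1}|+\eta/|D_j|$. By induction, the product of the factors in brackets is at most $e^{1/2}<2$.
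\end{proof}

A \emph{pseudo-orbit} is a sequence with $|y_{j+1}-Ty_j|\le C\delta$. Write
\[ E_j=\prod_{i=1}^{j-1}(-2y_i),\qquad\Pi_j=\prod_{i=0}^{j-1}|2y_i|. \]
Suppose that $\eta\ge\delta$, that $|y_1-v|\le C\eta$ and that $\eta|D_{j-1}|\le C/K$ for $1\le j\le p$. Then $p\le CL$ and $\eta A_p\le L^C/K$. By Lemma~\ref{lem:bind},
\begin{equation}\label{eq:bind}
|y_j-v_j|\le C\eta|D_{j-1}|,\qquad|y_j|\ge L^{-C},\qquad E_j=(1+o(1))D_{j-1}\qquad(1\le j\le p).
\end{equation}
For $\delta\le\eta<1/K$ this applies with $p=p(\eta)$, the least $p$ such that $\eta|D_{p-1}|\ge1/K$.

\begin{lemma}\label{lem:expand}
\begin{enumerate}
\item There is $C_1$ with the following property. For each $s\in M$ with $|s|\ge\Delta$ there is $1\le n\le C\sqrt L$ such that all pseudo-orbits with $|y_0-s|\le2K^{-C_1}$ satisfy
\[ |y_j|\ge\Delta/3\quad(j<n),\qquad1\lesssim\Pi_j\le5K\quad(j\le n). \]
Moreover, either they all have $\Pi_n\ge K/2$, or they all have $\Pi_n\ge L^{-C}$ and $|y_n|<\Delta$.
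\item Let $K^4\delta\le\Lambda\le1$. If a pseudo-orbit has $|y_j|\ge\Lambda$ for $0\le j<n$, then $\Pi_n\gtrsim\Lambda e^{n/L}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $n$ be the first time that $|(T^n)'(s)|\ge K$ or $|T^ns|<\Delta/2$. For $1\le j<n$, an induction as in Lemma~\ref{lem:bind} shows that orbits starting within $\Delta/(8jK)$ of $s$ stay within $\Delta/(4j)$ of the orbit of $s$ up to time $j$. So $T^j$ is monotone there, and $\Delta/(8jK)\le C\theta^j$. Hence $n\le C\sqrt L$ and $4^n\lesssim1$.

For large $C_1$ we get $|y_j-T^js|\le K^{-3}$ for $j\le n$, and so $\Pi_j=(1+o(1))|(T^j)'(s)|$. If $|T^ns|<\Delta/2$, then $\Pi_n\ge L^{-C}$ by Proposition~\ref{prop:koebe}(i). In both cases $\Pi_j\ge4^{-n}\Pi_n\gtrsim1$.

(ii) Split the pseudo-orbit into consecutive blocks of length at most $CL$. From a point $y$ with $|y|\ge\Delta$, use the block given by (i). If $|y|<\Delta$, use the block whose length $p$ is least with $|yD_{p-1}|\ge K$. By \eqref{eq:bind} with $\eta=y^2+\delta$, such a block contributes a factor at least $K$, and any initial part of it contributes at least $\Lambda/C$. A block of the first kind that contributes less than $K/2$ is followed by one of the second kind. So $\nu$ complete blocks contribute $\gtrsim K^{\nu/3}$, and the final incomplete block contributes $\gtrsim\Lambda$.
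\end{proof}

The next lemma shows that, while the orbit follows the critical orbit, the feedback acts as a single translation by $\delta J$.

\begin{lemma}\label{lem:J}
Let $(x_j,y_j)$ be an orbit of the coupled map with $|x_0-x_*|\lesssim\eps$. Put $\eta=y_0^2+\delta$ and suppose that $\eta|D_{j-1}|\le C/K$ for $1\le j\le p$. Then for these $j$,
\[ \big|y_j-T^{j-1}(Ty_0+\delta J(x_*))\big|\lesssim\delta+\delta(|y_0|+\eps)|D_{j-1}|. \]
\end{lemma}
\begin{proof}
Let $\gamma_j=\sum_{i\ge j}c(x_*,v_i)D_{j-1}/D_i$. Then
\[ \gamma_{j+1}+2v_j\gamma_j=-c(x_*,v_j),\qquad J(x_*)=c(x_*,0)+\gamma_1. \]
Also $|\gamma_j|\lesssim1$ for $j\le CL$: use Lemma~\ref{lem:expand}(ii) with $\Lambda=1/K$ for $i\le L^2$, and $|D_{j-1}/D_i|\le C4^j\lambda^{-i}$ for $i>L^2$.

Put $\hat y_j=y_j+\delta\gamma_j$ and $\tilde y_j=T^{j-1}(Ty_0+\delta J(x_*))$. Then $|\hat y_1-\tilde y_1|\lesssim\delta(\eps+|y_0|)$, and
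\[ \hat y_{j+1}-T\hat y_j=\delta\big(c_\eps(x_j,y_j)-c(x_*,v_j)\big)+2\delta\gamma_j(y_j-v_j)+\delta^2\gamma_j^2. \]
By \eqref{eq:bind}, this has modulus $\lesssim\delta(\eps+\eta|D_{j-1}|)$. Now $T\hat y_j-T\tilde y_j=-(\hat y_j+\tilde y_j)(\hat y_j-\tilde y_j)$, and products of the ratios $(\hat y_j+\tilde y_j)/(2v_j)$ are $1+o(1)$ by Lemma~\ref{lem:bind}. Therefore
\[ \frac{|\hat y_j-\tilde y_j|}{|D_{j-1}|}\lesssim\delta(\eps+|y_0|)+\delta\sum_{1\le i<j}\Big(\frac\eps{|D_i|}+\frac\eta{|v_i|}\Big)\lesssim\delta(\eps+|y_0|).\qedhere \]
\end{proof}

\subsection{Standard pairs}\label{sub:pairs}
Call an interval $I\subset M$ \emph{inner} if $I\subset[-\Delta,\Delta]$, and \emph{outer} if it misses $(-\Delta,\Delta)$. Put $\omega=K^{1/2}$ in the first case and $\omega=1$ in the second.

\begin{defn}
A \emph{standard pair} $\ell$ consists of a curve $\{(g(s),s):s\in I\}$ over an inner or outer interval, with
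\[ |g'|\le\omega K\eps,\qquad\delta|g''|\le\omega\eps^{1/8}, \]
and a density $w\ge0$ of bounded variation supported in $I$. We set $|\ell|=|w|_1$ and $Z(\ell)=\omega^{-1}\Var w$.
\end{defn}

Note that $|\ell|+|w|_\infty\lesssim Z(\ell)$. Let $(x_j(s),y_j(s))$ be the orbit of $(g(s),s)$, and let dots denote derivatives in $s$. Then $\dot y_1=-2s+O(\delta)$ and $\ddot y_1=-2+o(1)$.

\begin{lemma}\label{lem:deriv}
Let $n\le m$ and $r\ge\delta\eps^{3/4}$. Suppose that on an interval $I'\subset I$,
\[ 2r\le|\dot y_1|\le4r,\qquad|y_j|\ge K\delta\quad(1\le j<n),\qquad1\lesssim|E_j|\le CK/r\quad(1\le j\le n), \]
and that $Q=1+\sup_{I'}\sum_{1\le j<n}Kr/|y_j|\lesssim1$. Then for $1\le j\le n$,
\begin{gather*}
\Big|\frac{\dot y_j}{\dot y_1E_j}-1\Big|\le C\sum_{1\le i<j}\frac\delta{|y_i|}+K^C\frac{\eps\delta}r=o(1),\qquad|\ddot y_j|\le CQ|E_j|,\\
|\dot x_j|\le2|g'|+CmK\eps,\qquad\delta|\ddot x_j|\le2\delta|g''|+K^C\eps^{1/4}.
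\end{gather*}
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:slow} and \eqref{eq:fast} gives
\begin{align*}
\dot x_{j+1}&=(1+O(\eps))\dot x_j+O(\eps|\dot y_j|),&
\ddot x_{j+1}&=(1+O(\eps))\ddot x_j+\eps\,O(|\ddot y_j|+|\dot x_j|^2+\dot y_j^2),\\
\dot y_{j+1}&=(-2y_j+O(\delta))\dot y_j+O(\delta|\dot x_j|),&
\ddot y_{j+1}&=(-2y_j+O(\delta))\ddot y_j+O(\dot y_j^2+\delta|\ddot x_j|+\delta|\dot x_j|^2).
\end{align*}
We use induction. The bounds at earlier times give $|\dot y_i|\le CK$ and $|\ddot y_i|\lesssim1/r$. Since $\eps\delta/r\le\eps^{1/4}$, the estimates for $x$ follow. For $y$, divide the equations by $E_{j+1}$ and sum. The factors $1+O(\delta/|y_i|)$ have product $1+O(m/K)$, and the remaining terms satisfy
\[ \frac{\delta|\dot x_i|}{|E_{i+1}|}\lesssim\eps\delta,\qquad\frac{\dot y_i^2}{|E_{i+1}|}\le\frac{CKr}{|y_i|},\qquad\frac{\delta|\ddot x_i|+\delta|\dot x_i|^2}{|E_{i+1}|}\lesssim\eps^{1/8}.\qedhere \]
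\end{proof}

We now cut $I$ into finitely many \emph{pieces} $I'$. Each piece has a depth $r$. It is either discarded or given a time $n\le CL^2$ for which Lemma~\ref{lem:deriv} applies.

\medskip\noindent\textbf{Outer pieces.} If $I$ is outer, cut it by a grid of mesh $K^{-C_1}$, and take $n$ from Lemma~\ref{lem:expand}(i) at a point of the piece. The hypotheses of Lemma~\ref{lem:deriv} hold for some $r\gtrsim1$.

\medskip
If $I$ is inner, the pieces are the components of $\{2r\le|\dot y_1|<4r\}$, where $r\ge\delta\eps^{3/4}$ is a power of $2$. There are at most $CL$ of them. Each has length at most $2r$, and $r-C\delta\le|s|\le2r+C\delta$ on it. The remaining central interval has length $O(\delta\eps^{3/4})$. We assign it depth $0$ and discard it.

\medskip\noindent\textbf{Shallow pieces.} If $r\ge K^2\delta$, let $n$ be least with $r|D_{n-1}|\ge K$. Then \eqref{eq:bind} applies with $\eta=r^2+\delta$ and $p=n$, and gives the hypotheses with $Q\le2$.

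\medskip\noindent\textbf{Deep pieces.} If $r<K^2\delta$, choose $s_0\in I'$. Let $n\ge1$ be the first time that
\[ r|E_n(s_0)|\ge K\qquad\text{or}\qquad|y_n(s_0)|<K^4\delta. \]
We discard the piece if the first inequality fails at this time.

To check the hypotheses, let $p=p(\delta)$. At $s_0$ we have $|E_j|\ge C^{-1}$ for $j\le p$ by \eqref{eq:bind}. For $p<j\le n$, Lemma~\ref{lem:expand}(ii) gives $|E_j|\gtrsim\delta^{-1}\cdot\delta e^{(j-p)/L}$. Hence $|E_j|\gtrsim1$ and $n\le CL^2$. The bounds extend to $I'$ by induction. Indeed, if the hypotheses hold on $I'$ up to time $j<n$, then $|y_j(s)-y_j(s_0)|\le CKr\le CK^3\delta$. So $y_j(s)/y_j(s_0)=1+O(1/K)$ and $E_{j+1}(s)/E_{j+1}(s_0)=1+O(m/K)$. Again $Q\le2$.

\medskip
Push each retained piece forward by $n$ iterates, together with its density, and cut the image at $y=\pm\Delta$. The resulting curves with densities are the \emph{children} of $\ell$. They are \emph{born} $n$ units of time after $\ell$.

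\begin{lemma}[Growth lemma]\label{lem:growth}
The children $\ell'$ of $\ell$ are standard pairs, and
\[ \sum_{\ell'}Z(\ell')\le K^{-1/3}Z(\ell)+K^C|\ell|. \]
\end{lemma}
\begin{proof}
Let $\Lambda=\inf_{I'}|\dot y_n|$, and let $\omega'$ be the weight of a child coming from $I'$. Either $\Lambda\ge K/3$, or $\omega=1$, $\omega'=K^{1/2}$ and $\Lambda\ge L^{-C}$. In both cases
\begin{equation}\label{eq:gain}
\min\{\Lambda,\Lambda^2\}\,\omega'/\omega\ge K^{2/5}.
\end{equation}
By Lemma~\ref{lem:deriv}, the slope $|\dot x_n/\dot y_n|$ of the child is at most $Cm\omega K\eps/\Lambda\le\omega'K\eps$. Its second derivative, multiplied by $\delta$, is at most
\[ \frac{\delta|\ddot x_n|}{\dot y_n^2}+\frac{\delta|\dot x_n\ddot y_n|}{|\dot y_n|^3}\le\frac{2\omega\eps^{1/8}}{\Lambda^2}+K^C\eps^{1/4}\le\omega'\eps^{1/8}. \]
Since $|\ddot y_n/\dot y_n|\le CQ/r$, the density of the child has variation at most
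\[ C\Lambda^{-1}\Big(\Var(w1_{I'})+\frac Qr\int_{I'}w\Big). \]
If $\ell$ is inner, the bracket is at most $C\Var w$ and there are at most $CL$ pieces. If $\ell$ is outer, the brackets sum to at most $3\Var w+K^C|\ell|$. Now use \eqref{eq:gain}.
\end{proof}

We count $\ell$ among its own descendants, with birth time $0$. The descendants born at any given time have total mass at most $|\ell|$. Summing the growth lemma therefore gives
\begin{equation}\label{eq:tree}
\sum_{\ell'\text{ born by time }m}Z(\ell')\lesssim Z(\ell).
\end{equation}

\subsection{Equidistribution of standard pairs}\label{sub:equi}
We first compare a single step with a one-dimensional model. Let $|x_*-g|_\infty\lesssim\eps$ and $t=\delta J(x_*)$. For $j\ge1$, put $\tilde y_j(s)=T^{j-1}(Ts+t)$ if $\ell$ is inner, and $\tilde y_j(s)=T^js$ if $\ell$ is outer.

\begin{prop}\label{prop:compare}
Let $I'$ be a piece of depth $r\ge\delta^{3/5}$.
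\begin{enumerate}
\item On $I'$ we have $|y_j-\tilde y_j|\lesssim\delta^{3/5}$ for $1\le j\le n$, and $|y_j|,|\tilde y_j|\ge\Delta/3$ for $1\le j<n$.
\item If $\psi$ is bounded and $\tilde w$ is supported in $I'$, then
\[ \Big|\int(\psi(y_n)-\psi(\tilde y_n))\,\tilde w\,ds\Big|\lesssim\delta^{3/5}|\psi|_\infty\Var\tilde w. \]
\end{enumerate}
The same holds with $T^js$ in place of $\tilde y_j(s)$ if the errors $\delta^{3/5}$ are replaced by $\delta^{2/5}$.
\end{prop}
\begin{proof}
The piece is outer or shallow. Put $\alpha=\delta(1+\eps/r)$. Since $\eps\le\delta^{1/3}$, we have $\alpha\le2\delta^{11/15}$ and $\alpha/r\le2\delta^{2/15}$. Now $|y_j-\tilde y_j|\lesssim\alpha$, by Lemma~\ref{lem:J} for shallow pieces and because $4^n\lesssim1$ for outer ones. The lower bounds in (i) come from \eqref{eq:bind} and Lemma~\ref{lem:expand}(i).

The same two results give $|\tilde y_j|\gtrsim1$ for $1\le j<n$ and $1\lesssim|\dot{\tilde y}_j|\lesssim1$ for $j=n$, together with $|\dot{\tilde y}_j|\lesssim1$ for $j<n$, on the $K^C\alpha$-neighbourhood of $I'$. Hence $|\ddot{\tilde y}_n/\dot{\tilde y}_n|\lesssim1/r$ there. By Lemma~\ref{lem:deriv}, $|\dot y_n/\dot{\tilde y}_n-1|\lesssim\alpha/r$ on $I'$. So $y_n=\tilde y_n\circ\zeta$, where
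\[ |\zeta-\mathrm{id}|\lesssim\alpha,\qquad|\zeta'-1|\lesssim\alpha/r. \]
Extend $\zeta$ to $\R$ by translations. Then
\[ |\zeta_*\tilde w-\tilde w|_1=|\tilde w-(\tilde w\circ\zeta)\zeta'|_1\lesssim\alpha\Var\tilde w+\alpha r^{-1}|\tilde w|_1\lesssim\alpha\Var\tilde w, \]
because $|I'|\lesssim r$. This proves (ii). For the last assertion, note that $|\tilde y_j-T^js|\lesssim\delta/r$, and apply Proposition~\ref{prop:shift} with $R=r/2$.
\end{proof}

\begin{lemma}\label{lem:equi}
Let $\ell$ be a standard pair, $x_*\in g(I)$, $t=\delta J(x_*)$ and $m/2\le k\le m$. Let $\phi,\phi_1,\phi_2$ have Lipschitz norm at most $1$, with $\mu(\phi_2)=0$. Then
\begin{enumerate}
\item $\displaystyle\Big|\int\phi(y_k)\,w\,ds-|\ell|\big(\mu(\phi)+\cR_t(\phi)\big)\Big|\lesssim\delta^{3/5}Z(\ell)$;
\item $\displaystyle\Big|\int\phi_1(y_j)\phi_2(y_k)\,w\,ds-|\ell|\,\mu(\phi_1\,\phi_2\circ T^{k-j})\Big|\lesssim\delta^{2/5}Z(\ell)$ for $0\le j<k$.
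\end{enumerate}
\end{lemma}
\begin{proof}
(i) For the moment allow any $0\le k\le m$. Along each orbit, write $\phi(y_k)-\phi(T^ky_0)$ as the telescoping sum of the terms
\begin{equation}\label{eq:tele}
\phi(T^{k-i'}y_{i'})-\phi(T^{k-i}y_i).
\end{equation}
Here $i<k$ runs over the birth times of the descendants containing the orbit. We take $i'=\min\{i+n,k\}$, or $i'=k$ if the orbit lies in a discarded piece.

Integrate \eqref{eq:tele} over the pieces of each descendant. By \eqref{eq:tree}, pieces of depth less than $\delta^{3/5}$ have total mass $\lesssim\delta^{3/5}Z(\ell)$. They include all discarded pieces. On the others, replace the true step by the model. This uses Proposition~\ref{prop:compare}(ii) if $i+n\le k$, and Proposition~\ref{prop:compare}(i) otherwise. Outer pieces then contribute zero.

Let $w_i$ be the sum of the densities of the inner descendants born at time $i$, so that $\Var w_i\lesssim Z(\ell)$. Let $R=\delta^{2/5}$ and let $F_j$ be as in Proposition~\ref{prop:shift}. Using that proposition to remove the region $|s|>R$, we obtain
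\begin{equation}\label{eq:duhamel}
\Big|\int\phi(y_k)\,w-\int\phi\circ T^k\,w-\sum_{i<k}\int_{-R}^RF_{k-i-1}\,w_i\Big|\lesssim\delta^{3/5}Z(\ell).
\end{equation}

We next identify $w_i$ on $[-R,R]$. Let $\phi$ be any measurable function supported in $[-R,R]$ with $|\phi|_\infty\le1$. Then \eqref{eq:duhamel} still holds. Indeed, the Lipschitz constant was only used when $i+n>k$, and there both values of $\phi$ vanish by Proposition~\ref{prop:compare}(i).

Let $p=p(R^2)$. By \eqref{eq:bind}, $T^{p-1}$ is monotone on $[v-2R^2,v+2R^2]$ with derivative $\gtrsim R^{-2}$ in modulus, and the earlier images of this interval miss $[-R,R]$. By Proposition~\ref{prop:koebe}(ii), for each $j\le m$ the part of the interval that $T^j$ maps into $[-R,R]$ has measure $\lesssim R^3$. Pulling back by the fold gives
\begin{equation}\label{eq:return}
\Leb\{|s|\le R:|T^j(Ts+t')|\le R\}\lesssim R^{3/2}=\delta^{3/5},\qquad t'\in\{0,t\}.
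\end{equation}
So for such $\phi$ the sum in \eqref{eq:duhamel} is $\lesssim\delta^{3/5}Z(\ell)$. In other words, the density of $y_k$ is within $K^C\delta^{3/5}Z(\ell)$ of $\cL^kw$ in $L^1[-R,R]$. It is equally close to $w_k$: by Proposition~\ref{prop:compare}(i), an orbit that has only used pieces of depth at least $\delta^{3/5}$ can enter $[-R,R]$ only at the birth of an inner pair. By \eqref{eq:mix} and Proposition~\ref{prop:koebe}(iii),
\begin{equation}\label{eq:wi}
\int_{-R}^R\big|w_i-\rho_0|\ell|\big|\,ds\lesssim\delta^{3/5}Z(\ell),\qquad m/4\le i\le m.
\end{equation}

Return to \eqref{eq:duhamel} with Lipschitz $\phi$ and $k\ge m/2$. By \eqref{eq:mix}, we may replace the second integral by $|\ell|\mu(\phi)$. For $i\ge m/4$, use \eqref{eq:wi} to replace $w_i$ by $\rho_0|\ell|$. Proposition~\ref{prop:shift} then allows us to drop the terms with $i<m/4$, to replace $[-R,R]$ by $[-1,1]$ and to add the tail of the series \eqref{eq:R}. This proves (i).

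(ii) Use the same telescoping sum. Each term compares the values of $\phi_1(y_j)\phi_2(y_k)$ on two sequences, which follow the true orbit up to times $i'$ and $i$ respectively and follow $T$ afterwards. We apply the last assertion of Proposition~\ref{prop:compare}.

If $i'\le j$, its part (ii) applies directly. If $i'>j$, then $y_j$ is a monotone function of the coordinate on the piece. So multiplying the density by $\phi_1(y_j)$ increases its variation by a bounded factor, and we treat $\phi_2$ as we treated $\phi$. When $i<j<i'$, we also use Proposition~\ref{prop:compare}(i) to replace $\phi_1(y_j)$ by $\phi_1(T^{j-i}y_i)$.

Thus the integral in (ii) equals $\int\phi_1\circ T^j\,\phi_2\circ T^k\,w$, up to the stated error. For $j\ge L^2$, apply \eqref{eq:mix} to $\phi_1\,\phi_2\circ T^{k-j}$. For $j<L^2$, this integral is $O(2^j\theta^k\Var w)$, and both it and $\mu(\phi_1\,\phi_2\circ T^{k-j})$ are negligible.
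\end{proof}

\subsection{Deep returns}\label{sub:deep}
The discarded part of a standard pair has length $\lesssim\delta$. This suffices only when $\beta>2$. We show that it is much shorter for most values of $J$. Let $U=|J|_\infty+1$.

\begin{lemma}\label{lem:deep}
There is a smooth function $q:\R\to(0,\infty)$ with $|q'|\le q/h$ and $|q|_1\lesssim\delta h^{2/3}$ such that, for every standard pair and every $x_*\in g(I)$, the discarded part of $I$ has length at most $Cq(J(x_*))$.
\end{lemma}
\begin{proof}
Let $p=p(\delta)$ and $z(u)=T^{p-1}(v+\delta u)$. By \eqref{eq:bind}, $1/(2K)\le|z'|\le8/K$ on $[-U,U]$.

Consider a discarded deep piece of depth $r$, and let $y_j=y_j(s_0)$. Then $|y_n|<K^4\delta$, so $n>p$. Put $G=K^2\delta/r\in[1,K^2\eps^{-3/4}]$ and $P_j=E_j/E_p$. Since the piece is discarded,
\[ |P_j|\le2G\qquad(p\le j\le n). \]
Let $|u-J(x_*)|\le h$, and put $z_j=T^{j-p}z(u)$ and $e_j=z_j-y_j$. Lemma~\ref{lem:J} gives $|e_p|\le h$. We claim that
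\begin{equation}\label{eq:claim}
|z_{n'}|\lesssim\min\{(hG)^{1/2},hG^2\}\le h^{2/3}G\qquad\text{for some }n'\in[p,n].
\end{equation}

Given $\Lambda\in[K^4\delta,\Delta]$, let $n'$ be the first $j\ge p$ with $|y_j|<\Lambda$. Let $\Lambda'\ge\Lambda$ be the minimum of $1$ and of $|y_j|$ over $p\le j<n'$. We have $e_{j+1}=-(2y_j+e_j)e_j+O(\delta)$. As long as $j\le n'$ and $\sum_{p\le i<j}|e_i/y_i|\le\frac12$, Lemma~\ref{lem:expand}(ii) gives
\begin{equation}\label{eq:shadow}
|e_j|\le C|P_j|\Big(h+\delta\sum_{p<i\le j}|P_i|^{-1}\Big)\le K^{C_2}hG/\Lambda',
\end{equation}
where $C_2\ge1$ does not depend on $\Lambda$. Take $\Lambda=K^{C_2}(hG)^{1/2}$. Then \eqref{eq:shadow} gives $|e_j|\le\Lambda/K$, so by induction it holds up to time $n'$. In particular $|z_{n'}|\le2\Lambda$, which is the first bound in \eqref{eq:claim}.

For the second bound, suppose that $p\le j\le n'$, $j<n$ and $|y_j|\le\Delta$. Then $|z_j|\le2\Delta$, so $|P_j|\ge\frac12|(T^{j-p})'(z_p)|\gtrsim1$ by Proposition~\ref{prop:koebe}(i). Put $\eta=y_j^2+\delta$. By \eqref{eq:bind}, the next $p(\eta)$ points have modulus at least $L^{-C}$. Hence $j+p(\eta)<n$ and
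\[ 2G\ge|P_{j+p(\eta)}|\gtrsim|y_j|/(y_j^2+\delta). \]
So $|y_j|\gtrsim1/G$ if $y_j^2\ge\delta$, and $|y_j|\lesssim\delta G$ otherwise.

Since $\Lambda^2\ge\delta$, it follows that $\Lambda'\gtrsim1/G$. By \eqref{eq:shadow}, $|e_{n'}|\lesssim hG^2$. If $n'=n$ or $y_{n'}^2<\delta$, then $|y_{n'}|\lesssim\delta G$. Otherwise $\Lambda\gtrsim1/G$, so $|y_{n'}|<\Lambda\lesssim\Lambda^2G\lesssim hG^2$. This proves \eqref{eq:claim}.

Thus, for a suitable $C$, the $h$-neighbourhood of $J(x_*)$ lies in
\[ \mathcal B_r=\{u\in[-U,U]:|T^jz(u)|\le K^Ch^{2/3}\delta/r\text{ for some }0\le j\le m\}. \]
This set does not depend on the pair, and $r\Leb(\mathcal B_r)\lesssim\delta h^{2/3}$ by Proposition~\ref{prop:koebe}(ii). Let $q$ be the convolution of $h^{-1}\operatorname{sech}(\cdot/h)$ with $\delta\eps^{3/4}1_{[-U,U]}+\sum_rr1_{\mathcal B_r}$, where $r$ runs over the powers of $2$ in $[\delta\eps^{3/4},K^2\delta)$. It has the required properties.
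\end{proof}

\subsection{A martingale decomposition}\label{sub:mart}
Cutting $\{\xi\}\times M$ at $y=\pm\Delta$ expresses the initial law as three standard pairs. Along an orbit, let $\ell_k$ be the first descendant born at or after time $k$. Put $\ell_k=\dagger$ if the orbit is discarded before there is one, and let $\tau$ be the first $k$ with $\ell_k=\dagger$. Let $\cF_k$ be generated by $\ell_0,\dots,\ell_k$.

Choose a point $x_\ell\in g(I)$ for each pair. Put $\hat x_k=x_{\ell_k}$ for $k<\tau$ and $\hat x_\tau=\hat x_{\tau-1}$, so that $|\hat x_k-x_k|\lesssim\eps$. Put $Z_k=Z(\ell_k)/|\ell_k|\gtrsim1$. Below, $\tau'$ is a bounded stopping time with $1\le\tau'\le\tau$. A \emph{weight} is a function $W:\R^d\to(0,\infty)$ such that $\log W$ is $(C/h)$-Lipschitz.

\begin{prop}\label{prop:weight}
For every weight $W$, we have $\E\sum_{k<\tau'}W(\hat x_k)Z_k\lesssim\E\sum_{k<\tau'}W(\hat x_k)$. Moreover,
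\begin{equation}\label{eq:kill}
\PP(\tau'=\tau)\lesssim\min\Big\{\delta\,\E\tau',\ \E\sum_{k<\tau'}q(J(\hat x_k))\Big\}.
\end{equation}
\end{prop}
\begin{proof}
Consider the finite set of pairs that occur as $\ell_k$ with $k<\tau'$. It is closed under taking parents, and $W(x_\ell)$ changes by a factor at most $2$ from parent to child. Summing Lemma~\ref{lem:growth} over this set gives
\[ \sum W(x_\ell)Z(\ell)\le CW(\xi)+2K^{-1/3}\sum W(x_\ell)Z(\ell)+K^C\sum W(x_\ell)|\ell|. \]
Each pair occurs for at most $m$ values of $k$, and $\hat x_0=\xi$, so the first assertion follows. If $\tau'=\tau$, then the orbit is discarded from one of these pairs. Since $|w|_\infty\lesssim Z(\ell)$, we obtain \eqref{eq:kill} by taking $W=1$ and $W=q\circ J$.
\end{proof}

Define the approximate one-step generator
\[ \cG f(x)=\eps\,\cR_{\delta J(x)}(b(x,\cdot))\cdot\nabla f(x)+\eps^2\cA f(x). \]

\begin{lemma}\label{lem:mart}
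Let $W_1\le W_2$ be weights. Let $f\in C^3(\R^d)$ satisfy $|\nabla f|\le W_1$, $|\nabla^2f|\le W_2$ and $|\nabla^3f|\le W_2/h$. Then for $k\le\tau'$,
\[ f(\hat x_k)-f(\xi)=\sum_{j<k}\cG f(\hat x_j)+\mathcal M_k+e_k, \]
where $\mathcal M_{k\wedge\tau'}$ is a mean zero martingale and
\[ \E\max_{k\le\tau'}|e_k|\lesssim\eps|\nabla f|_\infty+\eps^{1/100}\,\E\sum_{j<\tau'}(\eps\delta^{1/2}W_1+\eps^2W_2)(\hat x_j). \]
\end{lemma}
\begin{proof}
Let $Y_k=\E[f(x_{k+m})\mid\cF_k]$, so that $|Y_k-f(\hat x_k)|\lesssim\eps|\nabla f|_\infty$ for $k\le\tau$. Let $\mathcal M$ be the martingale part of $Y$. By Proposition~\ref{prop:weight}, it suffices to show that on $\{k<\tau\}$,
\[ \big|\E[f(x_{k+m+1})-f(x_{k+m})\mid\cF_k]-\cG f(\hat x_k)\big|\lesssim\eps^{1/100}(\eps\delta^{1/2}W_1+\eps^2W_2)(\hat x_k)\,Z_k. \]
The conditional expectation is an average over $\ell_k$. Count time from the birth of $\ell_k$, so that $k+m$ becomes some $k'\in[m/2,m]$. Put $x_*=\hat x_k$ and $H=\nabla f\cdot b$. By Taylor's theorem, up to an error $\lesssim\eps^3W_2(x_*)/h$,
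\begin{align*}
f(x_{k'+1})-f(x_{k'})={}&\eps H(x_*,y_{k'})+\eps^2\big(\nabla f\cdot a+\tfrac12\nabla^2f(b,b)\big)(x_*,y_{k'})\\
&+\eps\,\partial_xH(x_*,y_{k'})\Big(g(y_0)-x_*+\eps\sum_{j<k'}b(x_*,y_j)\Big).
\end{align*}
Apply Lemma~\ref{lem:equi}(i) to the first line. For the terms of order $\eps^2$, the correction $\cR_t$ is negligible by Proposition~\ref{prop:shift}.

Since $\partial_xH(x_*,\cdot)$ has mean zero, Lemma~\ref{lem:equi}(ii) applies to the second line. The function $g-x_*$ extends to $M$ with Lipschitz norm $\lesssim\eps$, so its contribution is $\lesssim\eps^2\delta^{2/5}W_2(x_*)Z_k$. Up to the same error, the sum over $j$ gives $\eps^2\sum_{i\ge1}\mu((\partial_xH\circ T^i)\,b)$. The main terms add up to $\cG f(x_*)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We prove Theorem~\ref{thm:threshold}(i) at the same time. If $\beta\ge2$, let $N=\eps^{-2}$ and $t_0=2$, and let $V$ be a large closed ball about $\xi$.

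If $\beta<2$, let $N=\eps^{-1}\delta^{-1/2}$. We first check that the differential equation has a unique solution in $\Omega$. Existence follows from the continuity of $B$. Write $B(x)=\tilde B(J(x),x)$, where $\tilde B(u,x)=\Phi_u(b(x,\cdot))$ is continuous, and Lipschitz in $x$. Along a solution in $\Omega$, the quantity $u=J(X)$ is strictly monotone and
\[ \frac{dX}{du}=\frac{\tilde B(u,X)}{\nabla J(X)\cdot\tilde B(u,X)}. \]
The right-hand side is locally Lipschitz in $X$. This determines the trajectory, and then its parametrisation. Let $V\subset\Omega$ be a compact connected neighbourhood of $X([0,t_0])$.

In all cases, let $\tau'$ be the minimum of $\tau$, $[Nt_0]+1$ and the first $k$ with $\hat x_k\notin V$.

\begin{lemma}\label{lem:survive}
$\PP(\tau'=\tau)\to0$.
\end{lemma}
\begin{proof}
For $\beta>2$ this follows from the first bound in \eqref{eq:kill}. Let $\beta\le2$. We bound the occupation sum in \eqref{eq:kill} by a test function argument. For $u\ge-U$ put
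\[ \psi(u)=\int_{-U}^uq(u')\exp\big(-\kappa\eps^{-1}\delta^{1/2}(u-u')\big)\,du',\qquad f(x)=\int_{-U}^{J(x)}\psi(u)\,du, \]
where $\kappa$ is a constant. Then $\psi'=q-\kappa\eps^{-1}\delta^{1/2}\psi$, and
\[ \cG f=\big(\cG J-\tfrac12\kappa\eps\delta^{1/2}\sigma_J^2\big)\,\psi\circ J+\tfrac12\eps^2\sigma_J^2\,q\circ J. \]
On $V$ we have $\sigma_J^2\ge C^{-1}$.

If $\beta=2$, then $\cG J=O(\eps^2)$ on $V$, and we take $\kappa$ large and negative. If $\beta<2$, then $\cG J=\eps\delta^{1/2}(\nabla J\cdot B+o(1))$ on $V$. Replacing $J$ and $q(u)$ by $-J$ and $q(-u)$ in the definition of $f$ if necessary, we may assume that $\nabla J\cdot B>0$ there. We then take $\kappa$ small and positive. In both cases,
\begin{equation}\label{eq:positive}
\cG f\ge C^{-1}(\eps\delta^{1/2}\psi+\eps^2q)\circ J\ \text{ on }V,\qquad|\nabla f|_\infty\le C|q|_1,\qquad|f|_\infty\le C\eps\delta^{-1/2}|q|_1.
\end{equation}

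Since $|q'|\le q/h$, we have $\psi\ge C^{-1}hq$ on the range of $J$, and so $|\psi'|\le C\psi/h$. Thus Lemma~\ref{lem:mart} applies with the weights $W_1=C\psi\circ J$ and $W_2=C(q+\eps^{-1}\delta^{1/2}\psi)\circ J$. Take expectations at time $\tau'$. By \eqref{eq:positive}, the error sum is absorbed by $\E\sum\cG f(\hat x_j)$, and we obtain
\[ \eps^2\,\E\sum_{k<\tau'}q(J(\hat x_k))\le C\eps\delta^{-1/2}|q|_1. \]
By \eqref{eq:kill} and Lemma~\ref{lem:deep}, $\PP(\tau'=\tau)\lesssim\eps^{-1}\delta^{1/2}h^{2/3}\le\eps^{4/25}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:threshold}(i)]
Let $f\in C_c^\infty(\R^d)$. Uniformly on $V$, the function $N\cG f$ converges to
\[ \cA f\quad(\beta>2),\qquad\cA f+B\cdot\nabla f\quad(\beta=2),\qquad B\cdot\nabla f\quad(\beta<2). \]
The first case uses Proposition~\ref{prop:shift}, and the others use the definition of a scaling sequence. Lemma~\ref{lem:mart} with constant weights gives $\E\max|e_k|\to0$.

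By \cite[Theorems 3.9.1 and 3.9.4]{EK}, the processes $\hat x_{[Nt]\wedge\tau'}$ are tight. Their jumps tend to zero. By Lemmas~\ref{lem:mart} and~\ref{lem:survive}, every limit is a continuous process that solves the martingale problem for the corresponding operator, up to time $t_0$ or its exit from the interior of $V$.

If $\beta<2$, a solution of this problem follows $\dot X=B(X)$. It therefore equals $X$ and does not exit. If $\beta\ge2$, the martingale problem is well posed \cite{SV}. For $\beta>2$ this holds because $\bar a$ and $\Sigma^{1/2}$ are Lipschitz. For $\beta=2$ it holds because $\Sigma$ is continuous and uniformly positive definite and the drift is bounded. We then let $V$ increase to $\R^d$.

Finally, $|\hat x_k-x_k|\lesssim\eps$ for $k\le\tau'$, so the same limits hold for $x_{[Nt]}$.
\end{proof}

\section{Scaling sequences}\label{sec:scaling}
This section concerns $T$ alone. In Subsection~\ref{sub:good} we find scales at which the dynamics near the critical value is uniformly controlled. We prove Theorem~\ref{thm:scaling} in Subsection~\ref{sub:pfscaling} and complete the proof of Theorem~\ref{thm:threshold} in Subsection~\ref{sub:pfthreshold}. We regard infinite Birkhoff sums as distributions, following Grotta-Ragazzo \& Smania \cite{GS}.

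\subsection{Good scales}\label{sub:good}
Given $C_*>0$ and $\vartheta\in(0,1)$, call $\delta$ \emph{good} if there is $n$ such that
\begin{equation}\label{eq:good}
1\le\delta|D_n|\le4,\qquad|D_{j-1}/v_j|\le C_*\vartheta^{n-j}|D_n|\quad(1\le j\le n).
\end{equation}

\begin{prop}\label{prop:good}
For suitable $C_*$ and $\vartheta$ there are arbitrarily small good $\delta$. If $0$ is nonrecurrent, the constants can be chosen so that every small $\delta$ is good.
\end{prop}
\begin{proof}
By admissibility, for small $r$ the partial sums of
\[ \log|2v_j|-\tfrac12\log\lambda-1_{\{|v_j|<r\}}\log(1/|v_j|) \]
tend to infinity. Suppose that they reach a new maximum at $n$. Then the sum from $j$ to $n$ is nonnegative for all $j\le n$, so $|D_n/D_{j-1}|\ge\lambda^{(n-j)/2}r/|v_j|$. Hence $1/|D_n|$ is good.

If $0$ is nonrecurrent, the closure of the orbit of $v$ is uniformly expanding by Ma\~n\'e's theorem \cite[Chapter III]{MS}. Then the second condition in \eqref{eq:good} holds for every $n$. The first can be met since $|D_{n+1}|\le4|D_n|$.
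\end{proof}

For $g$ with $\int g=0$ and $v+\delta\operatorname{supp}g\subset M$, put
\[ \Psi^\delta_\phi(g)=\sum_{j\ge0}\int\phi(T^j(v+\delta z))\,g(z)\,dz. \]

\begin{lemma}\label{lem:Psi}
Let $\delta$ be good and let $g$ be supported in $[-S,S]$, where $S\ge2$. Then the absolute values of the terms of $\Psi_\phi^\delta(g)$ sum to at most
\[ C\|\phi\|\big(|g|_1\log S+|g|_1^{3/4}(\Var g)^{1/4}\big). \]
\end{lemma}
\begin{proof}
By \eqref{eq:good}, $\delta A_p\le C\vartheta^{n-p}$ for $p\le n$. Let $p=\max\{0,n-[C_3\log S]\}$, with $C_3$ so large that $C_0\delta SA_p\le\frac14$. By Lemma~\ref{lem:bind} and $\int g=0$, the terms with $j<p$ sum to at most $C\|\phi\||g|_1$.

By the same lemma, $\Gamma(z)=T^p(v+\delta z)$ is a diffeomorphism on $[-S,S]$, the variation of $\log|\Gamma'|$ is bounded, and $|\Gamma'|\ge C^{-1}\delta|D_p|\ge S^{-C}$. So the pushforward density satisfies $\Var(\Gamma_*g)\le S^C\Var g$. By \eqref{eq:mix}, the term with $j=p+i$ is at most $C|\phi|_\infty\min\{|g|_1,\theta^iS^C\Var g\}$. Now sum over $i$.
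\end{proof}

\subsection{Proof of Theorem~\ref{thm:scaling}}\label{sub:pfscaling}
By Proposition~\ref{prop:good}, it suffices to show that every sequence of good $\delta_i\to0$ has a subsequence with the stated properties.

\medskip\noindent\textbf{Convergence.} Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $l\in\mathbb Z$ put
\[ k_l(z)=z^{-1/2}1_{\{z>0\}}\big(\chi(2^{-l}z)-\chi(2^{1-l}z)\big),\qquad k_l^\delta=k_l1_{(0,1/\delta)}. \]
Changing variables in \eqref{eq:R} gives
\[ \delta^{-1/2}\big(\cR_{\delta u}(\phi)-\cR_{\delta u'}(\phi)\big)=\rho_0\sum_l\Psi_\phi^\delta(g_l),\qquad g_l=k_l^\delta(u-\cdot)-k_l^\delta(u'-\cdot). \]
Here $\Var g_l\le C2^{-l/2}$ and $|g_l|_1\le C2^{-l/2}\min\{2^l,|u-u'|\}$. For $u,u'$ in a bounded set, Lemma~\ref{lem:Psi} bounds the $l$th term by
\[ C\|\phi\|\max\{1,l\}\,2^{-l/2}\min\{2^l,|u-u'|\}^{3/4}. \]
This justifies the rearrangement, and bounds the sum by $C\|\phi\||u-u'|^{1/4}$.

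By a diagonal argument, pass to a subsequence along which $\Psi_\phi^{\delta_i}(g)$ has a limit $\Psi_\phi(g)$ for all $\phi\in C^1(M)$ and all $g\in C_c^\infty(\R)$ with $\int g=0$. By dominated convergence and the equicontinuity just proved, this is a scaling sequence, with
\begin{equation}\label{eq:Phi}
\Phi_u(\phi)=\rho_0\sum_l\Psi_\phi\big(k_l(u-\cdot)-k_l(-\cdot)\big).
\end{equation}

\medskip\noindent\textbf{Nonsmoothness.} Suppose that $\mu(\phi)=0$ and that $u\mapsto\Phi_u(\phi)$ is smooth on an open interval $I_0$. We show that $\sigma^2(\phi)=0$. Extend $\Psi_\phi$ to a distribution $\Psi$ by prescribing its value on one test function of nonzero integral.

Choose $l_0$ with $2^{l_0}$ much smaller than $|I_0|$, and let $k=\sum_{l\le l_0}k_l$. By Lemma~\ref{lem:Psi}, the part of \eqref{eq:Phi} with $l>l_0$ can be differentiated termwise any number of times. Hence $\Psi*k$ is smooth on $I_0$. We now use Abel's inversion. The function $k*k$ has compact support, vanishes on $(-\infty,0)$, is smooth on $(0,\infty)$, and equals $\pi$ on $(0,2^{l_0})$. So $(\Psi*k*k)'-\pi\Psi$ is smooth. It follows that $\Psi$ is a bounded function on some bounded open interval $I_1\subset I_0$.

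Fix $S$ with $\overline{I_1}\subset(-S,S)$, and let $\Gamma_i$ be the maps from the proof of Lemma~\ref{lem:Psi}. By Lemma~\ref{lem:bind} they are uniformly bounded on the complex disc of radius $S$, and $|\Gamma_i'|\ge S^{-C}$ on $[-S,S]$. A subsequence therefore converges smoothly to a diffeomorphism $\Gamma$ defined on $(-S,S)$.

By \eqref{eq:mix}, $\Theta(w)=\sum_{j\ge0}\int\phi\circ T^j\,w\,dy$ defines a distribution on the interior of $M$. The proof of Lemma~\ref{lem:Psi} shows that
\[ |\Psi(g)-\Theta(\Gamma_*g)|\le C\|\phi\||g|_1 \]
for test functions $g$ on $I_1$ with $\int g=0$. Hence $\Theta$ is a bounded function on $\Gamma(I_1)$.

Let $O$ be the open set on which $\Theta$ is a locally bounded function, and call this function $\psi$. For test functions $w$ supported away from $0$, we have $\Theta(w)=\int\phi w+\Theta(\cL w)$. So $T(O\setminus\{0\})\subset O$, and $\psi=\phi+\psi\circ T$ almost everywhere on $O$. Since $O$ is nonempty, applying \eqref{eq:mix} to $1_O$ and a density supported in $O$ gives $\mu(O)=1$. Thus the sums $\sum_{j<n}\phi\circ T^j=\psi-\psi\circ T^n$ are tight on $(M,\mu)$. By the central limit theorem, $\sigma^2(\phi)=0$.\qed

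\subsection{Proof of Theorem~\ref{thm:threshold}}\label{sub:pfthreshold}
It remains to prove (ii) and (iii). Let $\delta_i$ be given by Theorem~\ref{thm:scaling}, and put $\phi=\nabla J(\xi)\cdot b(\xi,\cdot)$. Then $\sigma^2(\phi)=\sigma_J^2(\xi)>0$. For each $\gamma>0$, the sequence $\gamma\delta_i$ is a scaling sequence. Its vector field $B_\gamma$ satisfies
\[ \nabla J(\xi)\cdot B_\gamma(\xi)=\gamma^{-1/2}\Phi_{\gamma J(\xi)}(\phi). \]
Since $J(\xi)\ne0$, Theorem~\ref{thm:scaling} shows that this is not constant in $\gamma$.

If $\beta=2$, Theorem~\ref{thm:main}(i) gives two limiting diffusions whose continuous drifts differ at the starting point. Their laws are therefore different.

If $\beta<2$, choose $\gamma$ with $\nabla J(\xi)\cdot B_\gamma(\xi)\ne0$. By Theorem~\ref{thm:main}(ii), for small $t_0>0$ we have $X_\eps(t_0\eps^{1-\beta/2})\to X(t_0)\ne\xi$ in probability along the corresponding sequence. Since $X_\eps(0)=\xi$ and $\eps^{1-\beta/2}\to0$, no subsequence is tight.\qed

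\section{Examples}\label{sec:examples}
We apply the results first to fully coupled systems and then to a parameter modulated by the slow variable.

\subsection{Fully coupled systems}
Let $H_x$, $x\in\R^d$, be diffeomorphisms of $\R$. Assume that $H_x(0)$ is bounded, and that all derivatives of positive order of $H_x(y)$ and $H_x^{-1}(y)$ in $(x,y)$ are bounded. Put $T_x=H_x\circ T\circ H_x^{-1}$ and $\mu_x=(H_x)_*\mu$.

The maps $T_x$ mix exponentially with uniform constants, and $\mu_x(\phi)$ is smooth in $x$ for smooth $\phi$. Moreover, $T$ is modelled by a Young tower with exponential tails \cite{BLS}. By \cite{F1}, the family $T_x$ therefore satisfies the functional correlation bound of \cite{F2} uniformly, with every polynomial rate.

Let $\tilde a,\tilde b$ have finite $C^3$ norms, with $\mu_x(\tilde b(x,\cdot))=0$ for all $x$. Consider
\begin{equation}\label{eq:full}
x_{k+1}=x_k+\eps^2\tilde a(x_k,\tilde y_k)+\eps\tilde b(x_k,\tilde y_k),\qquad\tilde y_{k+1}=T_{x_k}\tilde y_k,
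\end{equation}
where $x_0=\xi$ and $\tilde y_0$ has a density on $H_\xi(M)$. Define $J$ and $\sigma_J^2$ from
\[ b(x,y)=\tilde b(x,H_xy),\qquad c(x,y)=-\frac{\partial_xH_x}{\partial_yH_x}(Ty)\cdot b(x,y). \]

\begin{cor}\label{cor:full}
If $J(\xi)\ne0$ and $\sigma_J^2(\xi)>0$, then homogenisation fails for \eqref{eq:full}. There are $t_0>0$ and a sequence $\eps\to0$ along which $x_{[t\eps^{-3/2}]}$ converges in probability, uniformly on $[0,t_0]$, to a nonconstant solution of $\dot X=B(X)$.
\end{cor}
\begin{proof}
Put $y_k=H_{x_k}^{-1}\tilde y_k$. Then $y_{k+1}=H_{x_{k+1}}^{-1}H_{x_k}Ty_k$. By Taylor's theorem, this has the form \eqref{eq:fast} with $\beta=1$ and the stated $c$. Now apply the argument of Subsection~\ref{sub:pfthreshold}.
\end{proof}

In Example~\ref{exa} we have $H_x(y)=y+\sin x$. With $J_0=\sum_j\phi(v_j)/D_j$,
\[ J(x)=-J_0\cos x,\qquad\sigma_J^2(x)=J_0^2\,\sigma^2(\phi)\sin^2x. \]
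So Corollary~\ref{cor:full} applies when $\xi\notin\frac\pi2\mathbb Z$, $J_0\ne0$ and $\sigma^2(\phi)>0$.

Each of the last two conditions excludes a closed proper subspace of the smooth mean zero functions. For $J_0$, this holds because it is given by a nonzero atomic measure, whereas $\mu$ has no atoms. For $\sigma^2$, take a mean zero bump $\phi$ of height one at scale $R$ about $0$. By \eqref{eq:return}, Proposition~\ref{prop:koebe}(iii) and exponential mixing, $\sigma^2(\phi)=\mu(\phi^2)+o(R)$, which is positive for small $R$.

\subsection{Parameter modulation}
Let $\phi$ be smooth and mean zero with $\sigma^2(\phi)>0$, and let
\[ x_{k+1}=x_k+\eps\phi(y_k),\qquad y_{k+1}=v+\eps^\beta\tanh x_k-y_k^2,\qquad\xi\ne0. \]
Here $J(x)=\tanh x\sum_jD_j^{-1}$, and the sum is nonzero for every Collet--Eckmann quadratic map \cite{Le}. All parts of Theorem~\ref{thm:threshold} apply. Hence $X_\eps$ converges weakly if and only if $\beta>2$, and the limit is then a Brownian motion with variance $\sigma^2(\phi)$ started at $\xi$.

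\end{document}
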